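# Sorting X + Y in O(n² (log log n)²) time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given two sets X and Y of n real numbers, we sort the n² sums x + y in O(n² (log log n)²) expected time. Reals are only added, subtracted and compared. This answers the question, open since the 1970s, of whether X + Y can be sorted in o(n² log n) time.

## 1. Introduction

Fredman [Fre76] attributes the problem of sorting X + Y to Berlekamp. It is Problem 41 of The Open Problems Project [DMO]. The best running time known for real inputs has been O(n² log n), the cost of sorting n² unrelated numbers.

**Previous results.**

- Harper, Payne, Savage and Straus [HPSS75] showed that Ω(n² log n) comparisons are needed if one uses only that the table of sums has sorted rows and columns.
- Fredman [Fre76] showed that O(n²) comparisons suffice. Lambert [Lam92] and Steiger and Streinu [SS95] gave explicit algorithms with that many comparisons, but their running times do not beat O(n² log n).
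- Kane, Lovett and Moran [KLM19] gave a linear decision tree of depth O(n log² n). No fast implementation is known.
- Real 3SUM is now solvable in truly subquadratic time [AV26, CIMY26], and it reduces to integer 3SUM [FPS26]. These results do not sort X + Y.

A preprint [Mun25] claims O(n²) time, but its Algorithm 1 makes Θ(n³) comparisons on x_i = i, y_j = nj. On that input, every row rescans almost the whole list built so far.

**Model.** We use the comparison-addition real RAM. This is a word RAM with O(log n)-bit words and random bits, together with real registers that can be added, subtracted and compared at unit cost. Reals cannot be multiplied or rounded.

**Theorem 1.** *There is a Las Vegas algorithm that sorts X + Y, for any two lists X, Y of n reals, in O(n² (log log n)²) expected time.*

The output has size n², so the bound is optimal up to the factor (log log n)². We do not reach O(n²), and we do not give a deterministic algorithm. Constants are not optimized.

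As a consequence, real 4SUM can be solved in the same time by sorting two sumsets and merging them. Likewise, real k-SUM for fixed k divisible by 4 takes O(n^{k/2} (log log n)²) expected time. The previous bound was O(n^{k/2} log n); see [GP18].

**Method.** We start from the key idea of Chan, Vassilevska Williams and Xu [CVX23]. If a sum a + b has many *witnesses* (a′, b′), then a small random sample contains one. Fredman's trick,

$$(a+b)-(a'+b')=(a-a')-(b'-b),\tag{1}$$

then turns questions about the sum into tests between a quantity depending only on X and one depending only on Y.

We take the witnesses of a sum to be its neighbours in sorted order, so that every sum has many. Section 2 shows how (1) compares sums by integer operations once a sampled witness is known. The main task is to find that witness without a binary search over the sample. Sections 3 and 4 turn closeness to a witness into equality of hash keys. Section 5 predicts the radius at which to hash, and Section 6 gives the algorithm.

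Fischer, Polak and Schmidt [FPS26] previously applied the Frank–Tardos method [FT87] to a small generating set of a real instance. Their generators come from small doubling, which is unavailable here. Our substitute, Lemma 3, is similar in spirit to a theorem of Cohen and Zakharov [CZ25] over 𝔽₂, but we prove it directly.

**Tools.** Besides radix sort and linear-time selection, we use two published results.

- **[FJ84]** If X and Y are sorted, the element of X + Y of any given rank can be found in O(n) time.
- **[LLL82, Proposition 1.39]** Given α ∈ ℚ^r and a rational ε ∈ (0,1), one can find in polynomial time w ∈ ℤ^r and an integer 1 ≤ q ≤ 2^{r(r+1)/4} ε^{−r} with ‖qα − w‖_∞ ≤ ε.

Multiplying a real by a b-bit integer takes O(b) operations. So does computing a b-bit integer quotient of two reals by long division.

## 2. Setup and Fredman's trick

Logarithms are base 2, and n is a sufficiently large power of two. Let N = n², and let λ be the least power of two with λ ≥ log n. We regard X and Y as disjoint labelled sets. A *pair* is an element p = (a,b) of X × Y, and in arithmetic expressions p stands for a + b.

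**Lemma 2.** *Let η = n^{−7}. A set of m ≤ n^{O(1)} reals can be preprocessed in O(m log² n) time so that any positive difference of two of them receives, in O(1) time, a positive O(log n)-bit integer code. If one difference exceeds 1 + η times another, it has the larger code.*

*Proof.* Sort the reals as z₀ < z₁ < ⋯. For each i and each 2^e ≤ m, store the distance from z_i to z_j for two indices j: the largest multiple of 2^e that is at most i, and the smallest that exceeds i (if in range). Given i < i′, let e be their highest differing bit. Rounding i up and i′ down gives the same j. Hence z_{i′} − z_i = y + y′ for stored numbers y ≥ y′ ≥ 0, which we find in O(1) time by table lookup.

Put ξ = η/16. Sort the O(m log m) positive stored numbers, and cut the list into *runs* wherever the ratio of consecutive numbers exceeds 1/ξ. For each number, compute its ratio to the first number of its run as a floating-point number with relative error ξ. Scanning the run, this takes O(log n) doublings and long-division steps per number.

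Shift the exponents so that the floats of each run exceed those of all earlier runs by a factor greater than 1/ξ. Each y now has an O(log n)-bit float ŷ = (1 ± ξ)Cy, where C depends only on its run. Zero is represented by zero.

The code of y + y′ is ŷ + ŷ′, rounded with relative error ξ and written exponent first. Its value is (1 ± 5ξ)C(y + y′), where C belongs to the run of y. This also holds when y′ lies in an earlier run, because then y′ < ξy and ŷ′ < ξŷ.

Consider two differences. If their larger terms lie in the same run, the claim follows from (1 + 16ξ)(1 − 5ξ) > 1 + 5ξ. Otherwise, the later run gives both the larger difference and the larger code. ∎

**Reduction to subproblems.** Let the input lists have length n₀, and put J = ⌈log² n₀⌉. Pad each list with repeated elements and cut it into J parts of size n, where n is a power of two and n₀ ≤ Jn ≤ 2n₀. We sort the J² sumsets of two parts separately, and merge the results in O(n₀² log J) time.

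Let S be the set of differences of two elements of the same part. Since |S| ≤ 2Jn², we can sort S in O(n₀²) time. If S = {0}, the subproblems are trivial. Otherwise, let ζ be the least positive gap in S. By (1), unequal sums in a subproblem differ by at least ζ.

For 0 ≤ i, j < n, replace the i-th element x of each X-part by n²x + iζ, and the j-th element y of each Y-part by n²y + njζ. Within each subproblem, this preserves strict inequalities and makes all sums distinct.

Recompute S and apply Lemma 2 to it, in O(n₀²) time. Extend the codes to zero and negative differences by sign. By (1), for any pairs p, c of a subproblem, we obtain an integer code(p,c) for p − c in O(1) time. It satisfies

$$|p-p'|>n^{-7}|p-c|\ \Longrightarrow\ \operatorname{code}(p,c)-\operatorname{code}(p',c)\text{ has the sign of }p-p'.\tag{2}$$

Indeed, either p − c and p′ − c have different signs, or one exceeds the other in absolute value by a factor greater than 1 + η.

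**From now on, X and Y form one subproblem.** Thus all N sums are distinct, and (2) is available.

For a power of two k, cut the sorted order of the pairs into consecutive *k-blocks* of k pairs. Assign each pair p to the *end* (minimum or maximum) of its k-block that is nearer in value, breaking ties toward the minimum. Let δ_k(p) be the distance from p to that end. Every pair outside the k-block of p is at distance more than δ_k(p) from p.

## 3. A small sample explains most near-collisions

Put γ = λ^{−5}, M = γ^{−40} = λ^{200} and T = ⌈n^β⌉. Here β ∈ (0, 1/4] is a constant that we fix in Section 4.

Suppose X × Y is partitioned into *cells* of size M. For sequences A in X and B in Y, let V(A,B) be the set of first coordinates of all pairs whose cell meets A × B. Let ⟨V⟩ be the set of sums of at most n differences v − v′ with v, v′ ∈ V. It includes the empty sum 0.

**Lemma 3.** *Let ε > 0. Let E ⊆ X × Y be such that any two pairs of E in the same cell differ by at most ε. Call (a,b) ∈ E V-isolated if no other (a′,b′) ∈ E in its cell satisfies dist(a − a′, ⟨V⟩) ≤ ε.*

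*If A and B each consist of T independent uniform samples, then the expected number of V(A,B)-isolated pairs is at most γN.*

*Proof.* Suppose not. We show that the entropy per term of a long random sum then drops substantially whenever its length doubles. Eventually it would become negative.

**Step 1: a dense graph of often-isolated pairs.** At least γN/2 pairs are isolated with probability at least γ/2. View them as edges between X and Y. Repeatedly delete vertices of degree below γn/8. A graph G ⊆ E with at least γN/4 edges remains.

Define the distributions μ(a) = deg(a)/|G| and ν(b) = deg(b)/|G|. Both are bounded pointwise by 4/(γn). We claim:

> (∗) If p ∈ G and t ≤ √T, and A ∼ μ^t and B ∼ ν^t are independent, then p is V(A,B)-isolated with probability at least 3/4.

To see this, take T uniform samples from X and keep each sample a with probability γnμ(a)/4. The kept samples are independent with law μ, and their expected number is γT/4. Do the same for Y. By a Chernoff bound, both sides keep at least λt samples with probability 1 − o(γ). These supply λ independent copies of the experiment in (∗).

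A pair isolated for a set V is isolated for every subset of V. So if (∗) failed, p would be isolated in the uniform experiment with probability at most (3/4)^λ + o(γ) < γ/2. This contradicts p ∈ G.

**Step 2: a large random matching.** Put t₀ = 64/γ². Define ψ(a,b) = |G|/(deg(a) deg(b)) on G, and ψ = 0 elsewhere. Then ψ ≤ t₀. For all vertices a and b of G,

$$\mathbb E_{b'\sim\nu}\,\psi(a,b')=\mathbb E_{a'\sim\mu}\,\psi(a',b)=1.$$

Let t ≤ √T be a multiple of t₀. Draw A = (a_i) ∼ μ^t and B = (b_j) ∼ ν^t independently. Split {1, …, t} into groups of size t₀. For i and j in the same group, independently *mark* position (i,j) with probability ψ(a_i,b_j)/(4t₀). The expected number of marks is t/4.

Write A_{−i} for A with entry i removed, and similarly B_{−j}. Let Π be the set of marked positions (i,j) such that:

- there is no other mark in row i;
- there is no other mark in column j;
- (a_i,b_j) is V(A_{−i}, B_{−j})-isolated.

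Condition on (i,j) being marked and on the pair (a_i,b_j), which then lies in G. Each of the three requirements fails with probability at most 1/4, the last by (∗). Hence Π is a matching with 𝔼|Π| ≥ t/16.

**Step 3: the entropy drops.** Draw further independent sequences A′ ∼ μ^t and B′ ∼ ν^t. Put Ω = (A,B,A′,B′) and

$$U=\textstyle\sum A+\sum B',\qquad U'=\sum A'+\sum B,\qquad Q=(\lfloor U/\varepsilon\rfloor,\lfloor U'/\varepsilon\rfloor).$$

Let H denote Shannon entropy, and define F(t) = H(⌊U/ε⌋). Then H(Q) = 2F(t), and W = ⌊(U + U′)/ε⌋ has entropy F(2t).

Let Z record Π, the cell of each matched pair, and all entries of Ω outside the matched pairs.

*The variables Z and Q together determine Ω.* Suppose Ω and Ω* are outcomes with the same Z and Q. They share B′, so |ΣA − ΣA*| < ε. For (i,j) ∈ Π,

$$a_i-a_i^*=\Big(\sum A-\sum A^*\Big)+\sum_{(i',j')\in\Pi\setminus\{(i,j)\}}(a^*_{i'}-a_{i'}).$$

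The cell of every other matched pair meets A_{−i} × B_{−j}. So the last sum lies in ⟨V(A_{−i}, B_{−j})⟩. Both outcomes have at position (i,j) a pair of E, and these two pairs lie in the same cell. Isolation forces them to be equal, which proves the claim.

It follows that H(Q | Z) ≥ H(Ω | Z) ≥ H(Ω) − H(Z).

To bound H(Z), give each value of Z the weight (t₀ + 1)^{−t}(M/N)^{|Π|}, multiplied by the μ- and ν-probabilities of its unmatched entries. There are at most (t₀ + 1)^t possible matchings and N/M cells, so the weights sum to at most 1. Thus H(Z) ≤ 𝔼 log(1/weight). The unmatched entries cancel in H(Ω) − H(Z), leaving

$$H(Q\mid Z)\ \ge\ \mathbb E\sum_{(i,j)\in\Pi}\log\frac{M}{N\mu(a_i)\nu(b_j)}-t\log(t_0+1)\ \ge\ \frac t{16}\log\frac{M\gamma^2}{16}-t\log(t_0+1).$$

The right side equals t((3/8) log(1/γ) − O(1)).

Given Q, the variable W has at most two possible values. Given Z, it has at most t + 1, since each matched sum is known up to ε. Therefore, for large n,

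$$F(2t)\le I(Q;Z)+H(W\mid Q)+H(W\mid Z)\le 2F(t)-H(Q\mid Z)+1+\log(t+1)\le 2F(t)-\frac t4\log\frac1\gamma .$$

So doubling t lowers F(t)/t by at least (1/8) log(1/γ), which tends to infinity with n. Initially F(t₀)/t₀ ≤ 2 log n, and there are Ω(log n) doublings between t₀ and √T. Hence F becomes negative, a contradiction. ∎

## 4. A metric that can be hashed

Let V ⊆ X have r elements. The next lemma is the Frank–Tardos decomposition [FT87] in our model.

**Lemma 4.** *In time n · poly(r, log n), we can multiply X and Y by a common positive integer and compute reals m₁, …, m_d > 0 and integers 1 ≤ q_i ≤ 2^{poly(r, log n)}, with d ≤ r, such that*

$$q_{i+1}m_{i+1}\le m_i/n^4\quad\text{and}\quad V\subseteq\Lambda_1,\qquad\text{where }\Lambda_\tau=\Big\{\sum_i c_im_i:\ c_i\in\mathbb Z,\ |c_i|\le\tau q_i\Big\}.$$

*Proof.* Start with the vector z that lists V. While z ≠ 0, approximate z/‖z‖_∞ to poly(r, log n) bits by long division and apply [LLL82]. This gives an integer q in the stated range and w ∈ ℤ^r with ‖qz/‖z‖_∞ − w‖_∞ ≤ n^{−4}. Output q and m = ‖z‖_∞/q, and replace z by z − mw.

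We have ‖w‖_∞ ≤ q, and the new vector has norm at most m/n⁴. Zero coordinates stay zero, and a coordinate of largest magnitude becomes zero. So there are at most r rounds. To avoid dividing by q, multiply all other stored reals by q. ∎

All statements below are invariant under scaling, so we suppress the common multiplier. Write h_i = q_i m_i and h_{d+1} = 0. Then Σ_{j≥i} h_j ≤ (5/4)h_i, and ⟨V⟩ ⊆ Λ_{2n}.

The *clusters at radius ρ* of n labelled reals are the connected components obtained by joining reals at distance at most ρ. Each cluster has diameter at most nρ.

**Lemma 5 (folding).** *For an integer 1 ≤ τ ≤ 16n², in time n · poly(r, log n) we can write every x ∈ X ∪ Y as x = u(x) + f(x). Here u(x) = Σ e_i(x)m_i with integers |e_i(x)| ≤ 4nτq_i. For x, x′ both in X or both in Y,*

$$|f(x)-f(x')|\le 7n\cdot\operatorname{dist}(x-x',\Lambda_\tau).$$

*Proof.* Treat X and Y separately, starting from f₀(x) = x. At stage i = 1, …, d, cluster the values f_{i−1}(x) at radius 4τh_i.

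Within each cluster, consider the residues modulo m_i, relative to the cluster's minimum. On the circle of length m_i, some empty open arc of length at least m_i/n ends at the residue of a value z in the cluster. For x in this cluster, set

$$e_i(x)=\lfloor (f_{i-1}(x)-z)/m_i\rfloor,\qquad f_i(x)=f_{i-1}(x)-e_i(x)m_i.$$

The new values lie in [z, z + (1 − 1/n)m_i]. All quotients have magnitude at most 4nτq_i, so long division computes them within the time bound. Put f = f_d. Stages i, …, d together move a point by at most 5nτh_i.

Now write x − x′ = v + ω, where v = Σ c_j m_j ∈ Λ_τ. Let v_i = Σ_{j≥i} c_j m_j, so that |v_i| ≤ 2τh_i. Let Δ_i = f_i(x) − f_i(x′). Suppose that Δ_{i−1} = v_i + ω, as is true for i = 1. There are three cases.

1. If |ω| > 2τh_i, then |Δ_d| ≤ 2|ω| + 10nτh_i ≤ 7n|ω|.
2. If m_i/(2n) ≤ |ω| ≤ 2τh_i, the two points share a cluster at stage i. So |Δ_d| ≤ m_i + 10nτh_{i+1} ≤ 2m_i ≤ 4n|ω|.
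3. If |ω| < m_i/(2n), they again share a cluster, and |v_{i+1} + ω| < m_i/n. Then Δ_i − (v_{i+1} + ω) is a multiple of m_i of magnitude less than m_i. So Δ_i = v_{i+1} + ω, and we continue with stage i + 1.

If the third case holds at every stage, then Δ_d = ω. ∎

**The metric for block size k.** Let k be a power of two with λ^{201} ≤ k ≤ n.

1. Partition each k-block into cells of size M, uniformly and independently.
2. Draw A and B as in Lemma 3, and let V = V(A,B). Only the at most T² blocks meeting A × B need actually be partitioned.
3. Apply Lemma 4, and then Lemma 5 with τ = 16n².

Since r ≤ T²M, we can fix β so small that every poly(r, log n) bound in this section is at most n. For p = (a,b) and p′ = (a′,b′), define

$$D(p,p')=\max\{|f(a)-f(a')|,\ |f(b)-f(b')|,\ |u(a)+u(b)-u(a')-u(b')|\}.$$

Then |p − p′| ≤ 3D(p,p′), and D is a metric computable in O(1) time. The next lemma shows that most pairs retain many witnesses under D.

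**Lemma 6.** *With probability 1 − O(1/λ), over the construction and a uniform pair p, at least g = k/λ^{201} pairs p′ in the k-block of p satisfy D(p,p′) ≤ n⁴δ_k(p).*

*Proof.* Write δ = δ_k. Order the pairs by δ and cut the order into R = λ⁴ *windows* of equal size. Let ε_j be the largest δ in window j, and put ε₀ = 0. Only 2N/k pairs have δ = 0, so ε₁ > 0.

For the analysis only, let x = u°(x) + f°(x) be the decomposition of Lemma 5 with τ = 2n. Let 𝒞_j cluster f°(X), and separately f°(Y), at radius 14nε_j. Two pairs are in the same *class* if they have the same k-block, the same end, the same window j, and the same 𝒞_j-clusters in both coordinates.

*Most pairs lie in large classes.* Fix a window j and one of the two ends. Apply Lemma 3 to the set E of pairs with this window and end, taking ε = ε_j. A non-isolated (a,b) has a cell-mate (a′,b′) ∈ E and some v ∈ Λ_{2n} with |a − a′ − v| ≤ ε_j. By (1), |b′ − b − v| ≤ 2ε_j. By Lemma 5, the two pairs are in the same class. Summing over the 2R choices of E, the expected number of pairs with no cell-mate in their class is at most 2RγN = 2N/λ.

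Condition on A, B and the partitions of the blocks meeting A × B. This fixes all classes. Call a class *small* if it has at most k/(2M) pairs. In any other block, a pair in a small class has a cell-mate in its class with probability at most 1/2. So the expected number of pairs in small classes is at most 4N/λ + T²k = O(N/λ). Discard these pairs.

*Passing from ε_j to ε_{j−1}.* Call x *active at j* if its 𝒞_{j−1}-cluster has at most half as many elements as its 𝒞_j-cluster. Each x is active at most log n times. Two inactive elements of one 𝒞_j-cluster share a 𝒞_{j−1}-cluster.

Let α_j and α′_j be the fractions of X and Y that are active at j. The fraction of pairs whose two coordinates are both active at the pair's own window is at most

$$\sum_j\min(1/R,\ \alpha_j\alpha'_j)\le\sum_j\sqrt{\alpha_j\alpha'_j/R}\le\sum_j\frac{\alpha_j+\alpha'_j}{2\sqrt R}\le\frac{\log n}{\lambda^2}\le\frac1\lambda.$$

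Discard these pairs too. Split what remains of each large class into two groups: pairs whose first coordinate is inactive, and the rest, whose second coordinate is inactive. From each group, discard the g pairs with least δ, or all its pairs if there are fewer. There are at most 2MN/k large classes, so this discards at most 4MgN/k = 4N/λ pairs.

Let p = (a,b) be a surviving pair in window j, and let p′ = (a′,b′) be one of the g pairs discarded from its group. Since p′ lies between p and their common end, |p − p′| ≤ δ(p). Suppose a and a′ are inactive; the other case is symmetric. Then

$$|f^\circ(a)-f^\circ(a')|\le 14n^2\varepsilon_{j-1}\le 14n^2\delta(p).$$

The number v = u°(a) − u°(a′) lies in Λ_{16n²}. By (1), both a − a′ and b′ − b are within 15n²δ(p) of v. Lemma 5 bounds the first two terms of D(p,p′) by 105n³δ(p). The third term is then at most (210n³ + 1)δ(p) ≤ n⁴δ(p). ∎

**Lemma 7 (keys).** *After O(n²) expected preprocessing time, the following holds with probability at least 1 − 1/n. For any radius σ > 0, after O(log n) further time, we can compute for any pair in O(1) time an O(log n)-bit key and seven search keys, such that*

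$$D(p,c)\le\sigma\ \Longrightarrow\ \text{the key of }c\text{ is a search key of }p\ \Longrightarrow\ D(p,c)\le n\sigma.$$

*Proof.* As σ varies, f(X) and f(Y) each have at most n clusterings. Tabulate them all. The keys of (a,b) include the clusters of f(a) and f(b) at radius σ. This handles the first two terms of D.

For the third term, let p = (a,b) and c = (a′,b′). For a function w on X ∪ Y, write Δw = w(a) + w(b) − w(a′) − w(b′). We have |Δe_j| ≤ 256n³q_j, and hence for every i,

$$\Big|\sum_{j>i}\Delta e_j\,m_j\Big|\le m_i/4.\tag{3}$$

Let Γ be the least power of two with Γ ≥ n⁴ max_j q_j. Let i be the first index with m_i ≤ 2σ. Let ℓ ≤ log Γ be the largest integer with 2^ℓ m_i ≤ 2σ. Define

$$\kappa(x)=\sum_{1\le j<i}e_j(x)\Gamma^j+\lfloor e_i(x)/2^\ell\rfloor .$$

If there is no such i, take i = d + 1 and omit the last term. In that case the argument below gives Δκ = 0 and Δu = 0, respectively. Note that the floor terms contribute to Δκ a value at distance less than 2 from Δe_i/2^ℓ.

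Suppose |Δu| ≤ σ. A first nonzero Δe_j with j < i would give |Δu| ≥ 3m_j/4 > σ by (3), so there is none. Then |Δe_i| m_i ≤ σ + m_i/4. By the choice of ℓ and Γ, this gives |Δe_i| ≤ (5/4)2^ℓ. Hence |Δκ| ≤ 3.

Conversely, suppose |Δκ| ≤ 3. By the size of Γ, we have Δe_j = 0 for all j < i. Hence |Δe_i| < 5 · 2^ℓ, and so |Δu| ≤ 11σ.

There are poly(r, log n) different functions κ, with values of poly(r, log n) bits. Tabulate them modulo a random prime in [n^{10}, 2n^{10}]. The key of (a,b) includes κ(a) + κ(b) modulo this prime, and its search keys add the offsets −3, …, 3.

A false match requires the prime to divide one of at most 7N²n nonzero integers of at most n bits each. This has probability below 1/n. Finally, binary searches select the tables for a given σ in O(log n) time. ∎

## 5. Predicting the radius

Different pairs must be hashed at very different radii. The next lemma shows that a pair can usually borrow a suitable radius from a few sampled rows and columns.

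**Lemma 8.** *Let t = λ² and k′ = λ⁴k ≤ N. Let φ be any nonnegative function on pairs, and let θ be the fraction of pairs with φ(p) > n⁴δ_k(p). Draw a₁, …, a_t ∈ X and b₁, …, b_t ∈ Y uniformly and independently, and put p = (a_t,b_t). With probability at least 1 − θ − O(1/λ), some (i,j) ≠ (t,t) satisfies*

$$\varphi(p)\le\varphi(a_i,b_j)\le 2n^4\delta_{k'}(p).$$

*Proof.* The *scale* of a nonzero real z is ⌊log |z|⌋. For Ω ∈ X^t × Y^t, let C(Ω,ρ) count the sequences in X^t × Y^t whose total is at distance less than ρ from the total of Ω. Define

$$L(\Omega)=\{\ell\in\mathbb Z:\ C(\Omega,2^{\ell+2})\ge 2\,C(\Omega,2^{\ell-1})\}.$$

The count is monotone in ρ and lies between 1 and n^{2t}. Treating each residue of ℓ modulo 3 separately gives |L(Ω)| ≤ 6t log n ≤ 6λ³.

Suppose the totals of Ω and Ω′ differ by a number of scale ℓ. The open intervals of radius 2^{ℓ−1} around the two totals are disjoint. Both lie within distance 2^{ℓ+2} of either total. So the smaller of the two counts at least doubles, and

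$$\ell\in L(\Omega)\cup L(\Omega').\tag{4}$$

Fix a position (i,j) and all entries of the sequence other than a_i and b_j. Write L(p) for the set obtained when (a_i,b_j) = p. Call p *covered* if some ℓ ∈ L(p) satisfies δ_k(p) < 2^{ℓ+1} and 2^ℓ ≤ δ_{k′}(p). The definition gives:

> (†) If p is uncovered, p′ lies in another k-block, and |p − p′| ≤ δ_{k′}(p), then the scale of p − p′ is not in L(p).

Consider the uncovered pairs assigned to one end of one k′-block. Let p₀ be the one nearest that end. Every other such p has |p − p₀| ≤ δ_{k′}(p). If p is outside the k-block of p₀, then (4) and (†) put the scale of p − p₀ in L(p₀).

Suppose two such pairs p and p′ give the same scale ℓ. Then |p − p′| < 2^ℓ ≤ min(δ_{k′}(p), δ_{k′}(p′)). By (4) and (†), they must lie in the same k-block.

So each end has at most (6λ³ + 1)k uncovered pairs. The uncovered fraction of all pairs is therefore at most 2(6λ³ + 1)k/k′ = O(1/λ).

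Now let Ω be the random sequence of the lemma. Call a position *good* if its pair p is covered and φ(p) ≤ n⁴δ_k(p). Each position is good with probability at least 1 − θ − O(1/λ). Assign every good position to some ℓ ∈ L(Ω) that covers it. Its pair then satisfies

$$\varphi(p)\le n^42^{\ell+1}\le 2n^4\delta_{k'}(p).$$

Among the positions assigned to ℓ, choose one with maximum φ. It supplies the required inequality for all the others. So at most 6λ³ of the t² = λ⁴ positions are good but lack such a partner. By symmetry, all positions have the same probability of lacking a partner, and the lemma follows. ∎

## 6. The algorithm

We maintain the partition of the pairs into K-blocks, with the blocks in order but each block unsorted.

Start with K = n. Sort X and Y, and select the sums of ranks n, 2n, … using [FJ84]. Merge this list with each sorted row a + Y. This takes O(n²) time.

**Proposition 9.** *Let K be a power of two with λ^{1000} ≤ K ≤ n. Given the K-blocks, we can compute the k-blocks, for some power of two k ≤ K^{0.96}, in O(N log log n) expected time.*

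Theorem 1 follows. After O(log log n) applications, we have K < λ^{1000}. Sorting every block by comparisons then costs O(N log log n). Summing over the J² subproblems of Section 2 gives the stated bound.

*Proof of Proposition 9.* Let s be the largest power of two with s ≤ K^{1/4}. Put k = λ^{202}K/s and k′ = λ⁴k. Then k′ ≤ K and λ^{201} ≤ k ≤ K^{0.96}. Probabilities below are over the algorithm's choices and a uniform pair p.

**Step 1: build the metric.** Construct D for block size k, together with the tables of Lemma 7. The k-blocks meeting A × B are obtained by sorting at most T² of the K-blocks. The total cost is O(N). If the conclusion of Lemma 7 fails, only the running time is affected; we include this event in the failure probabilities below.

**Step 2: sample witnesses.** Draw s independent uniform *samples* from each K-block. Remove repetitions and sort them. Let φ(p) be the least D-distance from p to a sample in its K-block.

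The samples miss g given pairs of the block with probability at most e^{−gs/K} = e^{−λ}. By Lemma 6, φ(p) ≤ n⁴δ_k(p) with probability 1 − O(1/λ).

**Step 3: list candidate radii.** Put t = λ², and draw a₁, …, a_{t−1} and b₁, …, b_{t−1} uniformly. By brute force, compute and sort:

- for each a ∈ X, the list of values φ(a,b_j);
- for each b ∈ Y, the list of values φ(a_i,b);
- one common list of values φ(a_i,b_j).

This takes n^{5/4} polylog n time. Each pair p = (a,b) now has three lists. By Lemma 8, with probability 1 − O(1/λ), one of them contains a radius σ* with

$$\varphi(p)\le\sigma^*\le 2n^4\delta_{k'}(p).\tag{5}$$

**Step 4: find a nearby sample.** In each K-block, for every distance ρ = D(c,c′) between distinct samples, *store* the radii ρ and ρ/(2n). Compute the keys of the block's samples at all its stored radii. Sort all stored and listed radii together, so that they have integer ranks.

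This takes O((N/K)s³ log n + n polylog n) = O(N) time. Stored radii are used only in comparisons, so we can avoid the division by multiplying everything they are compared with by 2n.

A *probe* of p at a listed radius σ works as follows. Let σ′ be the least stored radius of the block of p with σ′ ≥ σ. Return a sample c of the block whose key at σ′ is a search key of p, if there is one. If σ′ does not exist, return any sample of the block. The probe *succeeds* if it returns a sample c with D(p,c) ≤ 2n²σ. This takes O(1) time to test, with 2n²σ precomputed.

*If σ ≥ φ(p), the probe succeeds.* Let c₀ be a sample with D(p,c₀) ≤ σ.

- If σ′ does not exist, every sample is within σ of c₀, so D(p,c) ≤ 2σ.
- If σ′ ≤ 2nσ, Lemma 7 shows that some c is returned and that D(p,c) ≤ nσ′ ≤ 2n²σ.
- If σ′ > 2nσ, again some c with D(p,c) ≤ nσ′ is returned. Suppose c ≠ c₀, and put ρ = D(c,c₀) < 2nσ′. Every stored radius below σ′ is below σ. Applying this to ρ/(2n) gives ρ < 2nσ < σ′. Applying it to ρ gives ρ < σ. So D(p,c) ≤ 2σ.

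One probe for each of the N pairs takes O(N) time in total. A radix sort by block and radius rank finds all the radii σ′. A second radix sort by block, stored radius and key finds the matches.

For all pairs in parallel, run a binary search on each of the three lists, moving down after a success and up after a failure. This takes O(log log n) rounds of probes. Failures occur only at radii below φ(p). So in a list containing σ*, the search finds a success at a radius at most σ*.

Let c(p) be the returned sample nearest to p under D, or any sample of the block if none was returned. When (5) holds,

$$|p-c(p)|\le 3\cdot 2n^2\cdot 2n^4\,\delta_{k'}(p)\le n^7\delta_{k'}(p).\tag{6}$$

**Step 5: rank every pair among the samples.** For each pair p, count the samples c′ of its block with code(c′, c(p)) < code(p, c(p)). There are only (N/K)s² sample-to-sample codes. So one radix sort by reference sample and code gives all the counts in O(N) time.

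Use this count as an estimate of the rank of p among the samples. Find the exact rank by exponential search from the estimate, using real comparisons. This is always correct, and costs O(log(2 + error)).

If (6) holds, then by (2) the codes compare p correctly with every sample outside its k′-block. The error is then at most the number of samples inside that block, whose expectation is at most sk′/K = λ^{206}. By concavity of the logarithm, this case contributes O(log log n) to the expected cost per pair. The other case has probability O(1/λ) and costs O(log n), so it contributes O(1).

**Step 6: form the k-blocks.** The ranks divide each K-block into ordered pieces. Except with probability at most Ne^{−sk/K} ≤ 1/n, every k consecutive pairs of a K-block include a sample. In that case each piece has at most k pairs, so at most one boundary between k-blocks falls inside it. Linear-time selection splits all such pieces in O(N) total time. In the exceptional case, sort all pairs by comparisons.

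The output is always correct, and the expected time is O(N log log n). ∎
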